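# Fooling Boolean polynomial threshold functions with seed length polynomial in the degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an explicit pseudorandom generator that $\varepsilon$-fools every degree-$d$ polynomial threshold function on $\{\pm1\}^n$ with seed length $\tilde O(d^{20}/\varepsilon^2)\cdot\log n$. Earlier generators were trivial for $d\ge\log n$. The proof carries Lyu's method of fully derandomized restrictions from $\mathsf{AC}^0$ to real polynomials. For constant error, we also obtain a polylogarithmic seed for a threshold of $\mathsf{AC}^0$ circuits, and show that polylogarithmic independence fools a majority of $\mathsf{AC}^0$ circuits.

## 1. Introduction

A degree-$d$ *polynomial threshold function* (PTF) is a function $\mathbf 1[p(x)>0]$ on $\{\pm1\}^n$, where $p$ is a real polynomial of degree at most $d$. A random string $Z$ *$\varepsilon$-fools* $f$ if $|\mathbb Ef(Z)-\mathbb Ef(\mathcal U)|\le\varepsilon$, where $\mathcal U$ is uniform.

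### Previous results

Non-explicit generators for PTFs have seed length $O(d\log n+\log(1/\varepsilon))$. To my knowledge, the best explicit ones for general $d$ are the following.

| Source | Seed length |
|---|---|
| Meka and Zuckerman [MZ] | $\varepsilon^{-O(d)}\log n$ |
| Kane [Ka12] | $O_{c,d}(\varepsilon^{-11-c}\log n)$ for any $c>0$ |
| Kabanets and Lu [KL] | $\exp O\big(\sqrt{d\log n\,\log\log(n/\varepsilon)}\big)$ |

All are trivial for $d\ge\log n$, even with constant error. Much better generators exist for $d=1$ [GKM] and $d=2$ [KR].

For *Gaussian* inputs, Kelley and Meka [KM], and independently O'Donnell, Servedio and Tan with Kane [OST], achieved seed length $\mathrm{poly}(d/\varepsilon)\log n$. The Boolean analogue, singled out in [KM], remained open. The recent generators of [CHL+] fool Boolean-valued polynomials and $\mathsf{AC}^0[q]$, but do not cover signs of real polynomials.

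For size-$S$ $\mathsf{AC}^0$ circuits with a threshold gate on top, the best seed length was $2^{O(\sqrt{\log S})}+\mathrm{polylog}(1/\varepsilon)$ [ST], following [LVW, Vi07]. Polylogarithmic independence fools $\mathsf{AC}^0$ [Br]. Bounded independence also fools PTFs [DGJ+, DKN, Ka12], but the known bounds are at least exponential in $d$.

### New results

**Theorem 1.** For all $n\ge2$, $d\ge1$ and $0<\varepsilon\le1/2$, there is a generator that $\varepsilon$-fools every degree-$d$ PTF on $\{\pm1\}^n$ with seed length
$$O\big(d^{20}\,\varepsilon^{-2}\log^9(d/\varepsilon)\cdot\log n\big).$$
Each output bit is computable in time $\mathrm{poly}(d/\varepsilon,\log n)$.

This settles the Boolean problem and is nontrivial up to degree $n^{\Omega(1)}$. For every fixed $d\ge3$, it also lowers Kane's exponent of $1/\varepsilon$ from $11+c$ to $2+o(1)$.

**Theorem 2.** Suppose $\deg p\le d$ and $1\le|p(x)|\le M$ on $\{\pm1\}^n$. Then $k$-wise independence $\varepsilon$-fools $\mathbf 1[p>0]$ for some $k=(d\log(2M)/\varepsilon)^{O(1)}$.

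**Corollary 3.** Consider circuits of size $S\ge n$ and depth $h$, with a threshold gate on top and AND, OR and NOT gates below it.

1. They are $\varepsilon$-fooled by an explicit generator with seed length $\varepsilon^{-2}(\log(S/\varepsilon))^{O(h)}$.
2. If the top gate is a majority, they are $\varepsilon$-fooled by $\varepsilon^{-O(1)}(\log(S/\varepsilon))^{O(h)}$-wise independence.

Moreover, $\mathsf{Almost\text{-}PP}=\mathsf{BP}\cdot\mathsf{PP}$, where $\mathsf{Almost\text{-}PP}$ consists of the languages that lie in $\mathsf{PP}^A$ for almost every oracle $A$.

The exponent of $d$ is not optimized. For very small $\varepsilon$, the generators of [KL] and [ST] remain better.

### Method

Lyu's generator for $\mathsf{AC}^0$ [Ly] rests on a fully derandomized restriction lemma. We use both halves of his argument.

- **Decoupling**, which goes back to Kelley [Ke]. Fix the entire input first, and let it determine the witnesses to failure. A boundedly independent set of free variables is then unlikely to contain them.
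- **A noise string.** XOR the output with an independent string $Y$ that fools a tester for the event "this restriction is good". The restriction lemma then survives correlation between the free set and the assigned values. This saves the $\log n$ factor in the Ajtai–Wigderson iteration [AW].

Polynomials have no terms to serve as witnesses, so Section 4 extracts witnesses from their derivatives. Section 5 turns these into a derandomized multi-switching lemma. We use a mollifier, in the spirit of [Ka11, OST, KM], to pay for unstable inputs only once.

The natural tester for a PTF is no simpler than the PTF itself. Section 6 splits it into one part that ignores the free set and one part of *lower degree*. So $Y$ can be our own generator for degree $d-1$. The result is an XOR of $d$ copies of one distribution, as in Viola's generator for $\mathbb F_2$-polynomials [Vi09].

## 2. Preliminaries

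Polynomials $P(x)=\sum_S\hat P(S)x^S$ on a cube may take values in any finite-dimensional Euclidean space, with norm $|\cdot|$. Tuples denote orthogonal direct sums. Put
$$\|P\|_q=(\mathbb E|P|^q)^{1/q},\qquad w_j(P)=\sum_{|S|=j}|\hat P(S)|^2,\qquad \operatorname{Var}P=\sum_{j\ge1}w_j(P).$$
Call $P$ **$\ell$-flat** if $w_j(P)\le\ell^{-j}w_0(P)$ for all $j\ge1$.

The derivative $\partial_SP=\sum_{T\supseteq S}\hat P(T)x^{T\setminus S}$ commutes with fixing variables outside $S$. Define
$$W_\lambda(P,A;z)=\sum_{\emptyset\ne S\subseteq A}\lambda^{|S|}\,|\partial_SP(z)|^2 .$$
This is monotone in $A$, and $W_{a\lambda}\ge aW_\lambda$ for $a\ge1$.

A set drawn from $\mu_r$ contains each coordinate independently with probability $r$. A random set $\Lambda$ is *$k$-wise $\delta$-bounded* if $\Pr[S\subseteq\Lambda]\le\delta^{|S|}$ whenever $|S|\le k$. A string is *$k$-wise independent* if any $k$ of its coordinates are uniform. Strings are multiplied coordinatewise.

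We use hypercontractivity [OD] in two forms:
$$\|P\|_q^2\le\sum_j(q-1)^jw_j(P)\quad(q\ge2),\qquad \sum_j\rho^jw_j(f)\le\|f\|_{1+\rho}^2\quad(0\le\rho\le1).\tag{1}$$
The second is for scalar $f$. The first extends from scalars to vectors by the triangle inequality in $L^{q/2}$.

We also use the asymptotic Gotsman–Linial conjecture, recently proved by OpenAI [OAI]; see also [Gr]. The appendix gives a proof.

**Theorem 4** ([OAI]). A degree-$d$ PTF $f$ satisfies $\sum_i\Pr_x[f(x)\ne f(x^{\oplus i})]=O(d\sqrt n)$, where $x^{\oplus i}$ is $x$ with bit $i$ flipped.

**Tests.** A *degree-$d$ test* is a function $\psi(P(x))$, where $P$ is nowhere zero, $\deg P\le d$, and one of the following holds:

- *sign test:* $P$ is scalar and $\psi(v)=\mathbf 1[v>0]$;
- *ratio test:* $P=(P',P'')$ and $\psi(v',v'')=|v'|^2/(|v'|^2+|v''|^2)$.

Every PTF is a sign test, after a small shift of the constant term. Tests are closed under $f\mapsto1-f$ and under negating variables. For nonzero $v$ and $a$,
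$$|\psi(v)-\psi(a)|\le|v-a|/|a|.\tag{2}$$
This is clear for sign tests. For ratio tests, apply the norm-preserving contraction $v\mapsto(|v'|,|v''|)$ into the plane, and use $|\cos^2\alpha-\cos^2\alpha'|\le|\sin(\alpha-\alpha')|$.

## 3. Truly random restrictions

In this section $P$ and $Q$ are nowhere zero and have degree at most $d$. Define
$$\nu(Q)=\frac{\operatorname{Var}Q}{\|Q\|_2^2},\qquad I(Q)=\frac{\sum_i\|\partial_iQ\|_2^2}{\|Q\|_2^2},$$
so that $\nu(Q)\le I(Q)\le d$. Let $Q_{U,x}$ be $Q$ with the variables outside $U$ fixed according to $x$.

**Lemma 5.** Let $Q$ have $L$ variables, with $L$ even, and let $1\le j\le L/2$. For a uniform $j$-set $U$ and uniform $x$,
$$\mathbb E\,I(Q_{U,x})=O(jd^2L^{-1/2}\log L).$$

*Proof.* Write the expectation as $ja_j$. For fixed $U$, we have $I(Q_{U,x})=N(x)/D(x)$, where $D(x)=\|Q_{U,x}\|_2^2>0$. Both $N$ and $D$ have degree at most $2d$ in the $L-j\ge L/2$ variables outside $U$.

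Let $i\notin U$ be uniform. Applying Theorem 4 to $\mathbf 1[N-uD>0]$ and integrating over $u\in[0,d]$ gives
$$\mathbb E\left|\frac{N(x)}{D(x)}-\frac{N(x^{\oplus i})}{D(x^{\oplus i})}\right|=O(d^2/\sqrt L).$$
Between these two fractions lies
$$\frac{N(x)+N(x^{\oplus i})}{D(x)+D(x^{\oplus i})}=\frac{\sum_{i'\in U}\|\partial_{i'}Q_{U\cup\{i\},x}\|_2^2}{\|Q_{U\cup\{i\},x}\|_2^2}.$$
Given the set $U\cup\{i\}$, the element $i$ is uniform in it. So this quantity has expectation $ja_{j+1}$, and $|a_j-a_{j+1}|=O(d^2/(j\sqrt L))$. Sum these differences and use $a_{L/2}\le2d/L$. ∎

We remove the dependence on the number of variables by random bucketing, as in Peres [Pe].

**Lemma 6.** Let $j=10^6d^3$. For each variable $i$ of $Q$, choose $h(i)\in[j]$ and $a_i\in\{\pm1\}$ uniformly and independently. Put $\tilde Q(s)=Q((a_is_{h(i)})_i)$. Then $\mathbb E\,\nu(\tilde Q)\ge\nu(Q)/80$.

*Proof.* Let $\rho=\sqrt{d/j}=10^{-3}/d$. A set of size $2u\le2d$ meets every bucket evenly with probability at most $(2u-1)!!\,j^{-u}\le\rho^{2u}$. A set of odd size never does. So every $f$ of degree at most $2d$ satisfies
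$$\mathbb E_{a,h}|\mathbb E_s\tilde f|^2\le\sum_i\rho^iw_i(f).\tag{3}$$

Let $Q_0=Q-\mathbb EQ$ and $v=\operatorname{Var}Q$. We may assume $v>0$. The random variable $\|\tilde Q_0\|_2^2$ has mean $v$. By (3) with $f=|Q_0|^2$, and by (1), its second moment is at most
$$\|Q_0\|_{2+2\rho}^4\le(1+2\rho)^{2d}v^2\le1.005\,v^2.$$
We obtain three estimates.

- By Chebyshev, $\|\tilde Q_0\|_2^2\ge v/2$ except with probability $0.02$.
- By (3) with $f=Q_0$ and Markov, $|\mathbb E_s\tilde Q_0|^2\le v/4$ except with probability $4\rho$.
- By Markov, $\|\tilde Q\|_2^2\le10\|Q\|_2^2$ except with probability $0.1$.

With probability at least $1/2$ all three hold, and then $\nu(\tilde Q)\ge\nu(Q)/40$. ∎

**Proposition 7.** There is an absolute constant $c>0$ with the following property. If $0<\beta\le1/2$ and $r\le c\beta^2d^{-8}\log^{-2}(d/\beta)$, then for $\Gamma\sim\mu_r$ and uniform $z$,
$$\mathbb E\min\{1,\;W_1(P,\Gamma;z)/|P(z)|^2\}\le\beta .$$

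*Proof.* Let $j=10^6d^3$ and let $L\ge2j$ be even. Choose $h:[n]\to[L]$ and $a\in\{\pm1\}^n$ uniformly, and set $\tilde P(s)=P((a_is_{h(i)})_i)$. Choose a uniform $j$-set $U\subseteq[L]$ and a uniform $s$.

Let $\Gamma'=h^{-1}(U)$, and let $Q$ be $P$ with $x_i$ fixed to $a_is_{h(i)}$ for $i\notin\Gamma'$. Then $\Gamma'\sim\mu_{j/L}$, and the fixed values are uniform. Condition on $U$, $s$, $\Gamma'$, and the values of $h$ and $a$ outside $\Gamma'$. Then $\tilde P_{U,s}$ is distributed as $\tilde Q$ in Lemma 6. Lemmas 5 and 6 therefore give
$$\mathbb E\,\nu(Q)=O(d^5L^{-1/2}\log L).$$

Now fix $Q$. Form $\Gamma$ by keeping each element of $\Gamma'$ with probability $1/d$, and let $y$ be uniform on $\Gamma'$. Then
$$\mathbb E\,W_1(Q,\Gamma;y)=\sum_i\big((1+1/d)^i-1\big)w_i(Q)\le2\operatorname{Var}Q.$$
If $\nu(Q)\le1/2$, Chebyshev gives $|Q(y)|^2\ge|\mathbb EQ|^2/4\ge\|Q\|_2^2/8$ except with probability $8\nu(Q)$. Hence
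$$\mathbb E\min\{1,W_1(Q,\Gamma;y)/|Q(y)|^2\}\le24\,\nu(Q).$$
This bound is trivial if $\nu(Q)>1/2$.

Taking $L=\Theta(d^{10}\beta^{-2}\log^2(d/\beta))$ proves the claim for $r=j/(dL)$. Monotonicity gives it for all smaller $r$. ∎

## 4. Witnesses from derivatives

We will apply the next lemma at a fixed input $z$, with $c_S=|\partial_SP(z)|^2$. Its proof uses spread measures, an idea from [ALWZ, FKNP].

**Lemma 8.** Let $m\ge1$ be an integer, $\lambda\ge1$ and $\tau>0$. Let $c_S\ge0$ for $1\le|S|\le d$, and put $C_\lambda(A)=\sum_{S\subseteq A}\lambda^{|S|}c_S$. Suppose that
$$\Pr_{\Gamma\sim\mu_r}[C_1(\Gamma)\le\tau]\ge2^{-m}.$$
Let $\Lambda$ be $md$-wise $\delta$-bounded, where $u:=64\lambda m^2d^2\delta/r\le1$. Then:

- **(a)** $\Pr[C_\lambda(\Lambda)>\tau]\le u$.
- **(b)** Except with probability $2^{1-m}$, some set $J$ with $|J|\le md$ satisfies $C_\lambda(\Lambda\setminus J)\le\tau$.

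*Proof.* Scale so that $\tau=1$. Put $r_1=r/m$, $\kappa=1/(8md)$ and $\sigma=\kappa r_1/\lambda$, so that $\delta/\sigma=u/(8d)$. We repeatedly use $e^{v/8}-1\le v/7$ for $0\le v\le1$.

The union of $m$ independent samples of $\mu_{r_1}$ has law $\mu_{r'}$ for some $r'\le r$. Since $C_1$ is monotone, the hypothesis implies
$$\Pr_{\Gamma\sim\mu_{r_1}}[C_1(\Gamma)\le1]\ge1/2.\tag{4}$$

*The witnesses.* Choose numbers $b_S$ that maximize $\sum_Sb_S$ subject to
$$0\le b_S\le(\lambda/\kappa)^{|S|}c_S,\qquad\sum_{S\supseteq T}b_S\sigma^{|S|}\le\sigma^{|T|}\quad\text{for all }T\ne\emptyset.\tag{5}$$
Call $T$ *tight* if its constraint on the right is an equality. Tight sets have size at most $d$.

By maximality, $b_S=(\lambda/\kappa)^{|S|}c_S$ whenever $S$ contains no tight set. Put $B(A)=\sum_{S\subseteq A}\kappa^{|S|}b_S$. Then
$$C_\lambda(A)=B(A)\quad\text{if $A$ contains no tight set.}\tag{6}$$

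*The total mass is small.* For $\Gamma\sim\mu_{r_1}$, let $Z=\sum_{S\subseteq\Gamma}(\sigma/r_1)^{|S|}b_S$. Then $Z\le C_1(\Gamma)$, and $Z$ has mean $\bar b=\sum_Sb_S\sigma^{|S|}$. By (5),
$$\operatorname{Var}Z\le\sum_{S\cap S'\ne\emptyset}b_Sb_{S'}\sigma^{|S|+|S'|}r_1^{-|S\cap S'|}\le\sum_Sb_S\sigma^{|S|}\sum_{\emptyset\ne T\subseteq S}(\sigma/r_1)^{|T|}\le\bar b/7.$$
If $\bar b\ge2$, Chebyshev gives $\Pr[Z\le1]\le2/7$, contradicting (4). So $\bar b<2$, and
$$\sum_{T\text{ tight}}\delta^{|T|}=\sum_{T\text{ tight}}(\delta/\sigma)^{|T|}\sum_{S\supseteq T}b_S\sigma^{|S|}\le\bar b\,\big((1+\delta/\sigma)^d-1\big)\le\frac{2u}7.\tag{7}$$
Also
$$\mathbb EB(\Lambda)\le\sum_Sb_S(\kappa\delta)^{|S|}\le\bar b\,\kappa\delta/\sigma\le u/32.\tag{8}$$
Part (a) follows from (6), (7), (8) and Markov's inequality.

*Part (b).* Let $|U|\le md$. Split the following sum according to $T=S\cap U$. By (5), (8) and $\delta\le\sigma$,
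$$\sum_S\kappa^{|S|}b_S\,\delta^{|S\setminus U|}\le\frac1{32}+\sum_{\emptyset\ne T\subseteq U}\kappa^{|T|}\le\frac1{32}+\frac17<\frac12.$$
Expand $B(\Lambda)^m$ and sum over its $m$ sets one at a time, with $U$ the union of the earlier sets. This gives $\mathbb EB(\Lambda)^m\le2^{-m}$. So $B(\Lambda)\le1$ except with probability $2^{-m}$.

By (7), $\Lambda$ contains $m$ disjoint tight sets with probability at most $(2/7)^m$. If it does not, let $J$ be the union of a maximal disjoint family of tight sets in $\Lambda$. Then $|J|\le md$, and $\Lambda\setminus J$ contains no tight set. By (6), $C_\lambda(\Lambda\setminus J)\le B(\Lambda)$. ∎

## 5. A derandomized multi-switching lemma for polynomials

Fix $0<\beta\le1/2$ and an even integer $m\ge2$. Take $r=\Theta(\beta^2d^{-8}\log^{-2}(d/\beta))$ satisfying Proposition 7. Set
$$\gamma=2^{-m},\qquad t=md,\qquad\ell=4000md,\qquad\lambda=32\ell,\qquad k=2td(dt+1)+md.$$
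Let $\delta$ be the largest power of $1/2$ that is at most $r/(64\lambda m^3d^2)$.

**The mollifier.** Let $P_0=P$ be nowhere zero, of degree at most $d$. Let $\Gamma=(\Gamma_1,\dots,\Gamma_d)$ consist of independent samples of $\mu_r$. These sets appear only in the analysis. For $1\le j\le d$, define
$$P_j=\Big((\partial_SP_{j-1})_{\emptyset\ne S\subseteq\Gamma_j},\ \sqrt\beta\,\min_x|P_{j-1}(x)|\Big),\qquad g_\Gamma(z)=\exp\Big(-\sum_{j=1}^d\frac{|P_j(z)|^2}{|P_{j-1}(z)|^2}\Big).$$
Each $P_j$ is nowhere zero. Each step lowers a positive degree, so $P_d$ is constant. Since
$$|P_j(z)|^2\le W_1(P_{j-1},\Gamma_j;z)+\beta|P_{j-1}(z)|^2,$$
Proposition 7 gives, for uniform $z$,
$$\mathbb E\min\{1,|P_j(z)|^2/|P_{j-1}(z)|^2\}\le2\beta,\qquad\mathbb E[1-g_\Gamma(z)]\le2d\beta.\tag{9}$$

The next lemma tells a decision tree what to query.

**Lemma 9.** Let $\ell'\ge\ell$. Suppose $Q$ has degree at most $d$ on $\{\pm1\}^V$ and is not $\ell'$-flat. Then there are a set $T\subseteq V$ with $|T|\le2td$, and a set of *exceptional* inputs of density at most $2\gamma$, such that
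$$W_{32\ell'}(Q,V\setminus J;y)>|Q(y)|^2$$
whenever $y$ is not exceptional, $|J|\le t$ and $J\cap T=\emptyset$.

*Proof.* Choose $i$ to maximize $(\ell')^iw_i(Q)$. Since $Q$ is not flat, $i\ge1$ and $w_i(Q)>0$. Scale so that $w_i(Q)=1$. Then $w_j(Q)\le(\ell')^{i-j}$ for all $j$.

Let $H=(\partial_SQ)_{|S|=i}$. Its mean $(\hat Q(S))_{|S|=i}$ has norm $1$, and
$$w_j(H)=\binom{i+j}{j}w_{i+j}(Q)\le(d/\ell')^j.$$
By (1), $\|Q\|_m^2\le2(\ell')^i$ and $\|H-\mathbb EH\|_m\le1/10$. By Markov's inequality for $m$-th moments, all but a $2\gamma$ fraction of inputs $y$ satisfy
$$|Q(y)|^2\le8(\ell')^i,\qquad|H(y)-\mathbb EH|\le1/5.$$

Let $T$ consist of the variables $v$ with $\sum_{|S|=i,\,S\ni v}|\hat Q(S)|^2\ge1/(2t)$. Then $|T|\le2ti$.

Suppose $|J|\le t$ and $J\cap T=\emptyset$. The components of $\mathbb EH$ with $S\cap J=\emptyset$ have joint norm at least $1/\sqrt2$. So the same components of $H(y)$ have joint norm greater than $1/2$. They contribute more than $(32\ell')^i/4\ge8(\ell')^i$ to $W_{32\ell'}(Q,V\setminus J;y)$. ∎

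**The canonical tree.** Fix $\Gamma$, a set $\Lambda$, and values for the variables outside $\Lambda$. Build a decision tree on the variables in $\Lambda$ by the following rule at each node.

1. If $P_0,\dots,P_d$ are all $\ell$-flat on the current subcube, stop at a *good* leaf.
2. Otherwise, if $dt+1$ stages have been performed, stop at a *bad* leaf.
3. Otherwise perform a *stage*: take the first $P_j$ that is not $\ell$-flat on the current subcube, and query the set $T$ given for it by Lemma 9 with $\ell'=\ell$.

The tree has depth at most $k-md$.

**Proposition 10.** Let $z$ be uniform on a subcube with free set $V$. Let $\Lambda\subseteq V$ be $md$-wise $\delta$-bounded, and let $z,\Lambda,\Gamma$ be independent. Form the canonical tree using the values of $z$ outside $\Lambda$. Then
$$\mathbb E\big[g_\Gamma(z)\,\mathbf 1[z\text{ reaches a bad leaf}]\big]=O(md^2\gamma).$$

*Proof.* For $0\le j<d$, let $\mathcal F_j$ be the event that no set $J_j$ with $|J_j|\le t$ satisfies
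$$W_\lambda(P_j,\Lambda\setminus J_j;z)\le|P_j(z)|^2.\tag{10}$$

We claim that $\mathbb E[g_\Gamma(z)\mathbf 1_{\mathcal F_j}]\le2\gamma$. Fix $z$ and $\Gamma_1,\dots,\Gamma_j$. Put $c_S=|\partial_SP_j(z)|^2$ and $\tau=m|P_j(z)|^2$. There are two cases.

- Suppose $\Pr[C_1(\Gamma_{j+1})\le\tau]<\gamma$. Since $g_\Gamma(z)\le e^{-m}$ whenever $C_1(\Gamma_{j+1})>\tau$, the conditional expectation of $g_\Gamma(z)$ is at most $2\gamma$.
- Otherwise apply Lemma 8(b) with $m\lambda$ in place of $\lambda$. Since $W_{m\lambda}\ge mW_\lambda$, it gives $\Pr_\Lambda[\mathcal F_j]\le2\gamma$.

This proves the claim.

Conditioned on reaching a node, $z$ is uniform on that node's subcube. So $z$ is exceptional at some stage with probability at most $2(dt+1)\gamma$.

Suppose that no $\mathcal F_j$ occurs and that $z$ is never exceptional. Choose sets $J_0,\dots,J_{d-1}$ satisfying (10). That inequality persists when $\Lambda$ is replaced by its unqueried part. A stage never selects the constant $P_d$, and by Lemma 9 a stage for $P_j$ queries a new element of $J_j$. Hence there are at most $dt$ stages, and the leaf is good.

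The expectation is therefore at most $2d\gamma+2(dt+1)\gamma$. ∎

On a good leaf, a mollified test is close to a polynomial of low degree.

**Lemma 11.** Let $F=\psi(P_0)\,g_\Gamma$, where $\psi(P_0)$ is a test. Consider a subcube on which all $P_j$ are $\ell$-flat. On it there are real polynomials $\pi$ and $\omega$ of degree at most $md$ with
$$|F-\pi|\le\omega\ \text{ pointwise},\qquad\|\omega\|_2\le5(d+1)\gamma.$$
In particular, $md$-wise independence fools $F$ on this subcube with error $10(d+1)\gamma$.

The same holds if $P_0$ is scalar, $|P_0|\ge1$, and $\psi(v)=\mathbf 1[v>0]\,|v|^{-1/2}$.

*Proof.* Let $a_j$ be the mean of $P_j$ on the subcube. It is nonzero by flatness. Put $v_j=P_j(y)-a_j$ and $\xi=\max_j|v_j|/|a_j|$. Then $F(y)=\Psi(a+v)$, where
$$\Psi(u_0,\dots,u_d)=\psi(u_0)\exp\Big(-\sum_j|u_j|^2/|u_{j-1}|^2\Big).$$
The function $\Psi$ is real analytic near $a$. Let $\Psi_i$ be its homogeneous Taylor term of degree $i$ at $a$, and put $\pi=\sum_{i<m}\Psi_i(v)$. If $\xi=0$ then $F=\pi$, so assume $\xi>0$.

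We extend $\zeta\mapsto\Psi(a+\zeta v)$ holomorphically to the disc $|\zeta|\le1/(10\xi)$, by writing each squared norm as
$$|a_j|^2+2\zeta\langle a_j,v_j\rangle+\zeta^2|v_j|^2 .$$
This differs from $|a_j|^2$ by at most $0.21|a_j|^2$. So each quotient in the exponent has positive real part, and the exponential has modulus at most $1$. The factor $\psi$ has modulus at most $2$ in each case:

- For a sign test it is constant.
- For a ratio test its modulus is at most $1.21/0.79$.
- In the last case flatness gives $a_0^2\ge1/2$, and the factor is either $0$ or $(a_0+\zeta v_0)^{-1/2}$.

Cauchy's estimate now gives $|\Psi_i(v)|\le2(10\xi)^i$. If $\xi\le1/20$, the Taylor series converges to $F(y)$, and $|F-\pi|\le4(10\xi)^m$. If $\xi>1/20$, then $0\le F\le1$ gives
$$|F-\pi|\le1+2\sum_{i<m}2^{-i}(20\xi)^i\le5(20\xi)^m.$$
So we may take $\omega=5\cdot20^m\sum_j(|v_j|/|a_j|)^m$. Since $m$ is even, this is a polynomial of degree at most $md$. Flatness and (1) give $\|v_j\|_{2m}\le|a_j|/40$, which yields the bound on $\|\omega\|_2$. ∎

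## 6. The generator

Put $\theta=\varepsilon/(10d)$ and $\beta=\theta/(4d)$. Use the parameters of Section 5, with $m$ the least even integer above $C\log(d/\varepsilon)$ for a large constant $C$. Let $R=\lceil\delta^{-1}\ln(1/(\theta^5\delta))\rceil$. Then
$$1/r=O(d^{12}m^2\varepsilon^{-2}),\quad1/\delta=O(d^{15}m^6\varepsilon^{-2}),\quad R=O(d^{15}m^7\varepsilon^{-2}),\quad k=O(d^4m^2).$$
Since $\gamma=2^{-m}$, we can choose $C$ so that $Rmd^2\gamma/\theta$ is below any prescribed absolute constant.

**One block.** Sample the following objects independently:

- sets $\Lambda_1,\dots,\Lambda_R\subseteq[n]$, each having $k$-wise independent indicator bits of mean $\delta$;
- $k$-wise independent strings $X_0,X_1,\dots,X_R$.

Round $j$ fills the still unassigned coordinates of $\Lambda_j$ from $X_j$. The leftover set $A=[n]\setminus\bigcup_j\Lambda_j$ is filled from $X_0$. Call the resulting string $G$. Since $(1-\delta)^R\le\theta^5\delta$, the set $A$ is $k$-wise $\theta^5\delta$-bounded.

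**The output** is the product of $d$ independent copies of $G$.

For the analysis, let $G^*$ agree with $G$ outside $A$ and be truly uniform on $A$.

**Proposition 12.** $G^*$ $\theta$-fools every degree-$d$ test.

*Proof.* Let $f=\psi(P)$ and $F_\Gamma=fg_\Gamma$, with $\Gamma$ independent of the generator. Let $z^{(j)}$ be obtained by performing $j$ rounds and filling the other coordinates uniformly. So $z^{(0)}$ is uniform and $z^{(R)}=G^*$.

To compare $z^{(j-1)}$ with $z^{(j)}$, condition on the first $j-1$ rounds. They leave a subcube with some free set $V$. Put $\Lambda=\Lambda_j\cap V$. Now fix $\Gamma$, $\Lambda$ and the uniform values on $V\setminus\Lambda$, and consider the canonical tree.

Its depth is at most $k-md$. So $X_j$ reaches each leaf with the same probability as a uniform string. Conditioned on a leaf, it is $md$-wise independent on the unqueried variables.

On good leaves, apply Lemma 11. On bad leaves, use $F_\Gamma(z^{(j)})\ge0$ and $F_\Gamma(z^{(j-1)})\le g_\Gamma(z^{(j-1)})$. Averaging and applying Proposition 10 gives
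$$\mathbb EF_\Gamma(z^{(j)})\ge\mathbb EF_\Gamma(z^{(j-1)})-O(md^2\gamma).$$
Sum over the rounds and use (9):
$$\mathbb Ef(G^*)\ge\mathbb EF_\Gamma(G^*)\ge\mathbb Ef(\mathcal U)-2d\beta-O(Rmd^2\gamma)\ge\mathbb Ef(\mathcal U)-\theta.$$
The same bound for $1-f$ completes the proof. ∎

It remains to fill $A$ pseudorandomly. This set is sparse, but it is correlated with the values already assigned. We handle this with Lyu's noise string.

**Proposition 13.** Let $1\le d'\le d$. Suppose $Y$ is independent of $G$ and $\eta$-fools all tests of degree $d'-1$. Then $GY$ fools all tests of degree $d'$ with error $\eta+10\theta$.

*Proof.* Take $Y$ independent of all the randomness in $G$ and $G^*$. Let $f=\psi(P)$ be a degree-$d'$ test, and put $z=G^*Y$. Proposition 12 applies for each fixed $Y$, so $z$ $\theta$-fools every degree-$d$ test.

*Reduction to flatness.* Condition on $Y$ and on the $R$ rounds. Let $Q$ be the resulting restriction of $P$ to the variables in $A$. Suppose $Q$ is $(\ell/\theta^2)$-flat, with mean $a$. Then $\mathbb E|Q-a|^2\le\theta^2|a|^2$ under both uniform and $k$-wise independent inputs. By (2), both conditional expectations of $f$ are within $\theta$ of $\psi(a)$. Therefore
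$$|\mathbb Ef(GY)-\mathbb Ef(\mathcal U)|\le3\theta+\Pr[Q\text{ is not }(\ell/\theta^2)\text{-flat}].\tag{11}$$

Let $N_A=\big((\lambda/\theta^2)^{|S|/2}\partial_SP\big)_{\emptyset\ne S\subseteq A}$, so that $|N_A(z)|^2=W_{\lambda/\theta^2}(P,A;z)$. Define $P_1$ as in Section 5, using an independent $\Gamma_1\sim\mu_r$. Lemma 9, with $J=\emptyset$, bounds the probability in (11) by $2\gamma+\Pr[|N_A(z)|>|P(z)|]$. This is at most
$$2\gamma+\Pr\big[|P_1(z)|>|P(z)|\big]+\Pr\big[|N_A(z)|>|P_1(z)|\big].\tag{12}$$

*The first event does not involve $A$.* For fixed $\Gamma_1$, the function $|P_1|^2/(|P_1|^2+|P|^2)$ is a degree-$d$ test, and it exceeds $1/2$ on this event. By (9), its uniform mean, averaged over $\Gamma_1$, is at most $2\beta$. So the first probability in (12) is at most $2\theta+4\beta$.

*The second event has lower degree.* Put
$$\Phi=\frac{|N_A|^2}{|N_A|^2+\theta|P_1|^2}.$$
The indicator of the second event is at most $\Phi(z)+\theta$. For fixed $A$, $\Gamma_1$ and $G^*$, the function $y\mapsto\Phi(G^*y)$ is a test of degree $d'-1$. Hence
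$$\mathbb E\Phi(z)\le\eta+\mathbb E\Phi(x),$$
where $x$ is uniform and *independent of $A$ and $\Gamma_1$*.

Fix $x$. Let $\tau>0$ be the least number with $\Pr_{\Gamma_1}[|P_1(x)|^2\le\tau]\ge\gamma$. Then $|P_1(x)|^2\ge\tau$ except with probability $\gamma$. Also $\Pr[W_1(P,\Gamma_1;x)\le\tau]\ge\gamma$.

Apply Lemma 8(a) to $A$, with $\lambda/\theta^4$ in place of $\lambda$ and $\theta^5\delta$ in place of $\delta$. It shows that $W_{\lambda/\theta^4}(P,A;x)\le\tau$ except with probability $\theta$. When both estimates hold,
$$|N_A(x)|^2\le\theta^2\tau\le\theta^2|P_1(x)|^2,$$
and so $\Phi(x)\le\theta$. Thus $\mathbb E\Phi(x)\le\gamma+2\theta$. The second probability in (12) is therefore at most $\eta+\gamma+3\theta$.

The total error is at most $\eta+8\theta+3\gamma+4\beta\le\eta+10\theta$. ∎

**Proof of Theorem 1.** Tests of degree $0$ are constant, so the all-ones string fools them exactly. Apply Proposition 13 for $d'=1,\dots,d$. It shows that the product of $d$ independent copies of $G$ fools every degree-$d$ test with error $10d\theta=\varepsilon$.

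Each set and each string is sampled by evaluating a random polynomial of degree below $k$ over a binary field of size $O(n/\delta)$. This gives the stated time per output bit. The total seed length is
$$O\big(dRk\log(n/\delta)\big)=O\big(d^{20}m^9\varepsilon^{-2}\log(n/\delta)\big).$$
If $d/\varepsilon\le n$, then $\log(n/\delta)=O(\log n)$. Otherwise use $n$ truly random bits. ∎

## 7. Bounded independence and consequences

Let $\mathsf T_a$ be the operator that multiplies Fourier level $j$ by $e^{-aj}$. It is a contraction on every $L^q$ with $q\ge1$.

We use the scalar $L^{4/3}$ case of a theorem of Mendel and Naor [MN, Theorem 5.1]. There are absolute constants $c_0,C_0,B>0$ such that, if $0<a\le1$ and $f$ has no Fourier mass below level $k'$, then
$$\|\mathsf T_af\|_{4/3}\le C_0e^{-c_0k'a^B}\|f\|_{4/3}.$$
By duality, if $\|s\|_4\le1$, then $\mathsf T_as$ is within $C_0e^{-c_0k'a^B}$ in $L^4$ of a polynomial of degree below $k'$.

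**Proof of Theorem 2.** Put $u=\lceil\log_2(60M/\varepsilon)\rceil$. Use Section 5 with $P=p$, $\beta=\varepsilon/(8d)$, and a sufficiently large even $m=O(u+\log d)$. Define
$$\bar g=\mathbb E_\Gamma g_\Gamma,\qquad s=\mathbf 1[p>0]\,|p|^{-1/2}\,\bar g .$$
Both take values in $[0,1]$.

*Fourier tail.* Take $\Lambda\sim\mu_\delta$. In each canonical tree, approximate $\mathbf 1[p>0]|p|^{-1/2}g_\Gamma$ by the polynomial of Lemma 11 on good leaves, and by $0$ on bad leaves. The approximator has degree at most $k$ in the variables of $\Lambda$. By Lemma 11 and Proposition 10, its expected squared error is $O(md^2\gamma)$. Averaging over $\Gamma$ and using Jensen's inequality gives
$$\sum_S\hat s(S)^2\Pr[|S\cap\Lambda|>k]=O(md^2\gamma).$$
The probability is at least $1/2$ when $|S|>K:=8k/\delta$. By the choice of $m$, we get $\sum_{|S|>K}\hat s(S)^2\le64^{-u}$.

*Approximation in $L^4$.* Let $a=1/(8K)$ and $s_0=(\mathrm{Id}-\mathsf T_a)^us$. Then $\|s_0\|_2\le2\cdot8^{-u}$ and $\|s_0\|_\infty\le2^u$. Hence $\|s_0\|_4\le2\cdot2^{-u}$.

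The function $s-s_0$ is a linear combination of $\mathsf T_as,\dots,\mathsf T_a^us$, whose coefficients have absolute sum below $2^u$. Approximate each of these to within $4^{-u}$ in $L^4$. We obtain a polynomial $\tilde s$ of degree $O(uK^B)$ with $\|s-\tilde s\|_4\le3\cdot2^{-u}$.

*Sandwiching.* As in [Br], we finish by squaring. The polynomial $q=(1-p\tilde s^2)^2$ satisfies $q\ge\mathbf 1[p<0]$ pointwise, and has degree $(d\log(2M)/\varepsilon)^{O(1)}$. We have $\|p\tilde s^2-ps^2\|_2\le9M2^{-u}$ and $ps^2=\mathbf 1[p>0]\,\bar g^2$. By (9),
$$\mathbb Eq\le\Pr[p<0]+2\,\mathbb E[1-\bar g]+27M2^{-u}\le\Pr[p<0]+\varepsilon.$$
So every $(\deg q)$-wise independent $Z$ satisfies $\Pr[p(Z)<0]\le\Pr[p(\mathcal U)<0]+\varepsilon$. Apply the same argument to $-p$. ∎

**Proof of Corollary 3.** We use the standard probabilistic polynomials for $\mathsf{AC}^0$ [BRS, Ta], with the magnitude bound from [Br]. For a circuit of size $S$ and depth $h$, there is a random integer-valued polynomial that equals the circuit at each fixed input with probability at least $1-\varepsilon/(3S)$. Its degree, and the logarithm of its maximum absolute value on the cube, are $(\log(S/\varepsilon))^{O(h)}$.

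Substitute these polynomials into the top gate. This gives a random PTF that errs at each input with probability at most $\varepsilon/3$. Any distribution that $\varepsilon/3$-fools all these PTFs therefore $\varepsilon$-fools the circuit. Part 1 follows from Theorem 1. For a majority gate, the defining polynomial can be taken to have odd integer values, so part 2 follows from Theorem 2.

For the last claim, we follow Fortnow's argument for $\oplus\mathsf P$ [Fo]. Let $\mathcal L\in\mathsf{Almost\text{-}PP}$. By countability and the Lebesgue density theorem, one $\mathsf{PP}$ machine, with finitely many oracle answers hard-wired, decides $\mathcal L$ for a $0.99$ fraction of oracles.

Fix an input, and let $T$ be the running time. The number of accepting paths minus the number of rejecting paths is a polynomial of degree at most $T$ in fewer than $2^{T+1}$ oracle bits. Replace the oracle by the output of Theorem 1 with $\varepsilon=0.1$. The seed length and the time per query are $\mathrm{poly}(T)$, so $\mathcal L\in\mathsf{BP}\cdot\mathsf{PP}$.

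Conversely, $\mathsf{PP}$ is closed under truth-table reductions [FR]. So the error of a $\mathsf{BP}\cdot\mathsf{PP}$ algorithm on input $x$ can be reduced to $4^{-|x|}$. Read its random bits from the oracle. By Borel–Cantelli, it almost surely errs on only finitely many inputs, and these can be hard-wired. ∎

## Appendix: proof of Theorem 4

The theorem is due to OpenAI [OAI], and no novelty is claimed for this proof.

Let $f=\operatorname{sgn}p$ with $p$ nowhere zero. Put $N=2^n$, and index matrices by points of the cube. Let $V_j=\{\sqrt{|p|}\,q:\deg q\le j\}$. Let $\Pi_j$ be the orthogonal projection onto $V_j\ominus V_{j-1}$, which has dimension $\binom nj$. Put $D=\sum_j(j-n/2)\Pi_j$, so that $\|D\|_{\rm HS}^2=nN/4$.

Let $X_i$ be multiplication by $x_i$. It is symmetric and maps $V_j$ into $V_{j+1}$. So $\Pi_jX_i\Pi_l=0$ when $|j-l|>1$. With the unitary $\Omega=\sum_j\mathrm i^j\Pi_j$, it follows that
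$$DX_i-X_iD=(\Omega X_i\Omega^*-\Omega^*X_i\Omega)/(2\mathrm i).$$
This matrix has operator norm at most $1$, and its entries are $D(x,y)(y_i-x_i)$. Hence $|D(x,y)|\le1/2$ for $x\ne y$. Summing squared Hilbert–Schmidt norms over $i$ gives
$$\sum_{x,y}\operatorname{dist}(x,y)D(x,y)^2\le nN/4.$$

Let $\Sigma_0,\Sigma_1,\Sigma_2$ be the sums of $D(x,y)^2$ over ordered pairs at Hamming distance $0$, $1$ and at least $2$. Then $\Sigma_1+2\Sigma_2\le nN/4=\Sigma_0+\Sigma_1+\Sigma_2$. So $\Sigma_2\le\Sigma_0$, and
$$\sum_{\operatorname{dist}(x,y)=1}\big(\tfrac14-D(x,y)^2\big)\le2\Sigma_0,\tag{13}$$
where every summand is nonnegative.

Let $H$ be multiplication by $h(x)=f(x)x_1\cdots x_n$. Parity is orthogonal to all polynomials of degree below $n$. So $\Pi_jH\Pi_l=0$ when $j+l+d<n$.

Sample $(j,l)$ with probability $\|\Pi_jH\Pi_l\|_{\rm HS}^2/N$. Both marginals are $\mathrm{Bin}(n,1/2)$. Thus $a=j-n/2$ and $b=n/2-l$ have the same law, and $b-a\le d$.

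The variable $\Delta=a|a|-b|b|$ has mean zero. It satisfies $|\Delta|\ge(a-b)^2/2$, and its negative part satisfies $\Delta_-\le d(|a|+|b|)$. Therefore
$$\|DH+HD\|_{\rm HS}^2/N=\mathbb E(a-b)^2\le4\,\mathbb E\Delta_-\le4d\sqrt n.$$
In terms of entries, this says $\sum_{h(x)=h(y)}D(x,y)^2\le Nd\sqrt n$.

That sum includes the diagonal, and also the set $\mathcal E$ of ordered edges on which $f$ changes. By (13),
$$|\mathcal E|/4\le\sum_{(x,y)\in\mathcal E}D(x,y)^2+2\Sigma_0\le2Nd\sqrt n.$$
So the average sensitivity $|\mathcal E|/N$ is at most $8d\sqrt n$. ∎
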